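# The largest bulk gaps of β-ensembles, for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\beta>0$ the largest bulk gaps of a $\beta$-ensemble, jointly with their locations, converge to a Poisson process. The potential need only be $C^3$ near the intervals considered. This extends theorems of Feng–Wei and Charlier, which require $\beta=2$ and an analytic potential. It gives the Gumbel law for the largest gap of the GOE, the GSE, the circular $\beta$-ensemble and real symmetric Wigner matrices.

## 1. Introduction

Fix $\beta>0$ and let $\lambda_1<\dots<\lambda_n$ have law
$$\mathbb P(d\lambda)\propto\prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_i e^{-\frac{\beta n}{2}V_n(\lambda_i)}\,d\lambda .\tag{1}$$
The potential $V_n$ is measurable, may be infinite, and is such that (1) can be normalised. Throughout, $L=\log n$. A quantity is *negligible* if it decays faster than every power of $n$.

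### Previous results

Ben Arous and Bourgade [BB] found the first-order size of the largest gaps of the CUE and GUE. Figalli and Guionnet [FG] extended this to other $\beta=2$ models. Feng and Wei [FW] proved Gumbel fluctuations for the CUE and GUE. Bourgade [B] and Landon, Lopatto and Marcinek [LLM] transferred the GUE result to complex Hermitian Wigner matrices. Charlier [C] proved Gumbel fluctuations for (1) with $\beta=2$ and a regular analytic potential, assuming that the support is one interval or has only soft edges.

All these limit laws rest on determinantal structure. For $\beta\ge1$ and convex $C^4$ potentials, Johnston [J] proved Gaussian tail bounds, which give an upper bound of order $\sqrt L/n$. The first-order constant for the GOE, and the analogous questions for general $\beta$, are posed as problems in [LLM]. To my knowledge they have remained open.

### Results

Let $I$ be a finite union of compact intervals of positive length. We make two assumptions on an open set $\mathcal U\supset I$.

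**(H1)** $V_n\in C^3(\mathcal U)$, and its first three derivatives are bounded on $\mathcal U$, uniformly in $n$.

**(H2)** There are a continuous $\rho:\mathcal U\to(0,\infty)$ and $\alpha\in(0,\frac12]$ such that, except with negligible probability,
$$\Big|\tfrac1n\#\{i:\lambda_i\in K\}-\int_K\rho\Big|\le n^{-\alpha}\quad\text{for all intervals }K\subset\mathcal U.\tag{2}$$

We will see that $\rho$ is then Lipschitz near $I$.

Normalise the stationary process $\mathrm{Sine}_\beta$ to have intensity one, and let $p(s)$ be the probability that it has no point in $[0,s]$. Valkó and Virág [VV] proved that, with $r=2\pi s\to\infty$,
$$p(s)\sim\kappa_\beta\, r^{\gamma_\beta}\exp\Big(-\frac{\beta r^2}{64}+\frac{(\beta-2)r}{8}\Big),\qquad \gamma_\beta=\frac14\Big(\frac\beta2+\frac2\beta-3\Big),\tag{3}$$
for a constant $\kappa_\beta\in(0,\infty)$. In the classical cases [DIKZ, E],
$$\kappa_1=2^{13/24}e^{\frac32\zeta'(-1)},\qquad\kappa_2=2^{7/12}e^{3\zeta'(-1)},\qquad\kappa_4=2^{-13/12}e^{\frac32\zeta'(-1)}.$$
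Define $C_\beta=\frac\pi2\kappa_\beta(8/\beta)^{\gamma_\beta}e^{(\beta-2)^2/(4\beta)}$ and
$$r_n(t)=8\sqrt{\frac L\beta}+4-\frac8\beta+\frac{4}{\sqrt{\beta L}}\Big(t+\frac{1+\gamma_\beta}{2}\log(\beta L)+\log C_\beta\Big).$$

We weight the gaps by a Lipschitz function $\omega>0$ on $I$, normalised so that $\min_I\rho/\omega=1$. The choice $\omega\equiv\rho_I:=\min_I\rho$ gives the ordinary gaps, and $\omega=\rho$ gives the unfolded gaps. Put
$$v=\frac\rho\omega-1,\qquad A_n=\int_I\rho\,n^{-2v}dx,\qquad \nu_n(dx)=A_n^{-1}\rho\, n^{-2v}\mathbf 1_I\,dx,$$
and let $F_n$ be the distribution function of $\nu_n$.

**Theorem 1.** *Let $\beta>0$ and assume (H1) and (H2). For $i<n$ with $\lambda_i\in I$, define $\tau_i$ by*
$$2\pi n\,\omega(\lambda_i)(\lambda_{i+1}-\lambda_i)=r_n(\tau_i+\log A_n).$$
*Then $\sum_i\delta_{(F_n(\lambda_i),\tau_i)}$ converges in law, vaguely on $[0,1]\times(-\infty,+\infty]$, to the Poisson process with intensity $du\,e^{-\tau}d\tau$. In particular, the $k$-th largest $\tau_i$ converges to the law*
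$$\frac{e^{-k\tau}e^{-e^{-\tau}}}{(k-1)!}\,d\tau.\tag{4}$$
*The same holds if one also requires $\lambda_{i+1}\in I$.*

The hypotheses hold with no condition on the number of cuts or the type of edges.

**Proposition 2.** *Let $V:\mathbb R\to(-\infty,\infty]$ be lower semicontinuous and finite on a set of positive measure, with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Suppose its equilibrium measure has a density $\rho$ with $\int\rho^{1+\epsilon}<\infty$ for some $\epsilon>0$. Suppose that near $I$ the potential is $C^3$ and $\rho$ is continuous and positive. Then (H1) and (H2) hold for $V_n=V$.*

*They still hold if the weight $e^{-\beta nV/2}$ is multiplied by a fixed finite product $w(x)=\prod_j|x-c_j|^{a_j}$, with distinct $c_j\notin I$ and $a_j>-1$.*

Let $\Delta_{(k)}$ be the $k$-th largest gap $\lambda_{i+1}-\lambda_i$ with $\lambda_i\in I$.

**Corollary 3.**

**(a)** *In the setting of Proposition 2, suppose $\rho|_I$ has finitely many minimisers $u$, and that $\rho(x)-\rho_I\sim d_u|x-u|^{q_u}$ as $x\to u$ in $I$. Let $q=\max q_u$. Let $e_u=1$ if $u\in\partial I$ and $e_u=2$ otherwise, and set*
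$$A=\Gamma(1+\tfrac1q)\,\rho_I^{1+1/q}\sum_{u:\,q_u=q}e_ud_u^{-1/q}.$$
*Then the variable $\tau$ defined by $2\pi n\rho_I\Delta_{(k)}=r_n\big(\tau+\log A-\frac1q\log(2L)\big)$ converges to the law (4).*

**(b)** *Consider the GOE, or any real symmetric generalised Wigner matrix. This means that the entries are centred and independent up to symmetry, their variances are of order $1/n$ with row sums $1$, and each moment of $\sqrt n\,h_{ij}$ is uniformly bounded. Let $I=[a,b]\subset(-2,2)$ and $x_0=\max(|a|,|b|)$. Let $e_I=2$ if $a=-b$ and $e_I=1$ otherwise. Then the variable $\tau$ defined by*
$$n\sqrt{4-x_0^2}\,\Delta_{(k)}=8\sqrt L-4-\frac{9\log L}{4\sqrt L}+\frac4{\sqrt L}\Big(\tau+\log\frac{C_1e_I(4-x_0^2)^{3/2}}{4\pi x_0}\Big)$$
*converges to the law (4). Here $C_1=2^{-5/6}\pi e^{\frac14+\frac32\zeta'(-1)}$.*

**(c)** *Let $\phi_i$ be the cyclically ordered angles of the circular $\beta$-ensemble, and write $n(\phi_{i+1}-\phi_i)=r_n(\tau_i)$. Then $\sum_i\delta_{(\phi_i,\tau_i)}$ converges to the Poisson process with intensity $\frac{d\phi}{2\pi}e^{-\tau}d\tau$.*

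For $\beta=2$, part (a) contains the main theorem of [C]. The coefficient of $\log(2L)/\sqrt{2L}$ is then $(3q-8)/(2q)$, and $\log(C_2A)$ is the constant $c_{V,I}$ of that paper.

The main novelty is the case $\beta\neq2$. Even for $\beta=2$, Theorem 1 adds the locations of the gaps. It also allows non-analytic potentials, arbitrarily flat minima of $\rho$, singular points away from $I$, and several cuts with hard edges. We do not evaluate $\kappa_\beta$ for further values of $\beta$.

### Inputs and method

Besides (3), Theorem 1 uses two published facts about $\mathcal X=\mathrm{Sine}_\beta$.

- **Variance bound** [NV]. The number of points in an interval of length $t$ has variance at most $C\log(2+t)$.
- **DLR equations** [DHLM]. Given the points outside a bounded interval $\Lambda$, the number of points inside is determined. Their density is proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_i w_\Lambda(x_i)$, where the limit $w_\Lambda(x)=\lim_{P\to\infty}\prod_{u\in\mathcal X\setminus\Lambda,\,|u|\le P}|1-x/u|^\beta$ exists and is positive.

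The proof has two parts. A convexity argument first shows that gaps slightly below the extreme size obey the same law of large numbers as in $\mathrm{Sine}_\beta$ (Sections 2–4). Two changes of variables then extrapolate to the extreme size, one for each inequality (Section 5).

Several tools are borrowed. Loop equations and their change-of-variables form come from [Jo, BLS], and their use for local laws from [BMP]. Conditioning on exterior particles and exploiting convexity follows [BEY]; see also [EHL]. Concentration via the Prékopa–Leindler inequality is Maurey's argument [M], used for single gaps in [J]. Counting gaps through integrated hole probabilities follows [BB, FW].

## 2. The good event

Put $\ell=L^{2/3}$, $\mu_n=\frac1n\sum\delta_{\lambda_i}$ and $\mu(dx)=\rho\,dx$. Let $\mathcal G_0$ be the event (2), and fix a compact interval $J\subset\mathcal U$. We always take $n$ large.

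Sections 2 and 3 will also be applied to $\mathrm{Sine}_\beta$. In these two sections we therefore allow any number $N\le9n$ of particles in (1), and we do not assume that $\mathcal G_0$ is likely. Constants depend only on $\beta,\mathcal U,J,\rho,\alpha$ and the bound in (H1).

### Changes of variables

Let $\psi$ be Lipschitz, piecewise $C^1$ and compactly supported in $\mathcal U$. Write $\psi[x,y]=\frac{\psi(x)-\psi(y)}{x-y}$ and $\psi[x,x]=\psi'(x)$. Define
$$S_\psi=\frac\beta2\sum_{i,j}\psi[\lambda_i,\lambda_j]+\Big(1-\frac\beta2\Big)\sum_i\psi'(\lambda_i)-\frac{\beta n}2\sum_i(V_n'\psi)(\lambda_i),$$
$$Q_\psi=\sum_{i,j}|\psi[\lambda_i,\lambda_j]|^2+n\sum_i|\psi(\lambda_i)|^2 .$$
If $\psi$ is real and $\|\psi'\|_\infty\le\frac12$, then $T=\mathrm{id}+\psi$ is an increasing homeomorphism preserving each component of $\mathcal U$. Applying $T$ to every particle gives, for each event $\mathcal E$,
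$$\mathbb P(\mathcal E)=\mathbb E\big[\mathbf 1_{\mathcal E}(T\lambda)e^{W_\psi}\big],\qquad |W_\psi-S_\psi|\le CQ_\psi.\tag{5}$$
Here
$$W_\psi=\frac\beta2\sum_{i,j}\log(1+\psi[\lambda_i,\lambda_j])+\Big(1-\frac\beta2\Big)\sum_i\log T'(\lambda_i)-\frac{\beta n}2\sum_i\big(V_n(T\lambda_i)-V_n(\lambda_i)\big),$$
and the bound in (5) is Taylor's formula.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with compact support in $\mathcal U$ and equal to $1$ near $J$. Choose it nondecreasing to the left of $J$ and nonincreasing to the right. For $z=E+i\eta$ with $E\in J$ and $|\eta|\le1$, set
$$\psi_z(x)=\frac{\chi(x)}{z-x},\qquad \varphi_z(x)=\frac{1-\chi(x)}{z-x},\qquad G(z)=\int\frac{d\mu_n(x)}{z-x}.$$
Let $f=\chi V_n'$ and $\tilde f(z)=f(E)+i\eta f'(E)$, and define
$$R(z)=-\frac{\tilde f(z)^2}4+\int\frac{\tilde f(z)-f(x)}{z-x}\,d\mu_n(x)-\iint\varphi_z[x,y]\,d\mu_n(x)d\mu_n(y).$$
The first integrand equals $f'(E)+r/(z-x)$, where $r=f(E)-f(x)-f'(E)(E-x)$. We have $|r|\le C\min(|E-x|,|E-x|^2)$ and $|\partial_Er|\le C|E-x|$. Hence, for every configuration, $R$ is bounded by $C$ and is $C$-Lipschitz. Also $R(\bar z)=\overline{R(z)}$.

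When $z$ is not a particle, direct substitution gives
$$S_{\psi_z}=\frac{\beta n^2}2\Psi(z)+\Big(1-\frac\beta2\Big)\sum_i\psi_z'(\lambda_i),\qquad\Psi=\Big(G-\frac{\tilde f}2\Big)^2+R,\tag{6}$$
$$Q_{\psi_z}^{1/2}+\sum_i|\psi_z'(\lambda_i)|\le C\Big(n+\sum_i|z-\lambda_i|^{-2}\Big).\tag{7}$$
The terms containing $\tilde f$ cancel in $\Psi$, so $\Psi$ is holomorphic away from the particles.

**Proposition 4.** *There is an event $\mathcal G\subset\mathcal G_0$, with $\mathbb P(\mathcal G_0\setminus\mathcal G)$ negligible, on which the following hold. The function $\hat\rho=\sqrt R/\pi$ is $C$-Lipschitz on $J$, satisfies $c\le\hat\rho\le C$, and:*

**(a)** *For $x\in J$ and $\eta>0$,*
$$\sum_i\frac{\eta^2}{(\lambda_i-x)^2+\eta^2}\le C(\ell+n\eta).$$

**(b)** *For every interval $K\subset J$, $\ \big|n\mu_n(K)-n\int_K\hat\rho\big|\le L^2$.*

**(c)** *For $a<x<b$ in $J$,*
$$\Big|\frac n2V_n'(x)-\sum_{\lambda_j\notin(a,b)}\frac1{x-\lambda_j}-n\,\mathrm{p.v.}\!\int_a^b\frac{\hat\rho(y)\,dy}{x-y}\Big|\le\frac{CL^2}{\min(x-a,b-x)}.$$

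*Proof.* **The loop equation.** By (5), $\mathbb P(W_\psi>\ell^2)\le e^{-\ell^2}$, which is negligible. Let $\eta_0=C'\ell/n$ with $C'$ large, and let $\eta_0\le\eta\le1$. Apply this bound to the real and imaginary parts of $\pm t\psi_z$, where $t=\ell\eta/n$. It gives $|S_{\psi_z}|\le CtQ_{\psi_z}+2\ell^2/t$.

Since $\sum_i|z-\lambda_i|^{-2}\le n|G|/\eta$, (6) and (7) yield
$$|\Psi(z)|\le\frac{C\ell}{n\eta}\big(1+|G(z)|^2\big),$$
with $C$ independent of $C'$. A union bound over a net of mesh $n^{-5}$ makes this simultaneous in $z$. Let $\mathcal G$ be the intersection of this event with $\mathcal G_0$. As $|G|^2\le2|\Psi|+C$, for $C'$ large we obtain
$$|G|\le C,\qquad|\Psi|\le C\ell/(n\eta)\qquad(\eta_0\le\eta\le1).\tag{8}$$
The sum in (a) equals $n\eta|\operatorname{Im}G(x+i\eta)|$, increases with $\eta$, and is at most $N$. This proves (a).

**An approximation of $G$.** Fix a small $\eta>0$. By (2), $-\operatorname{Im}G\ge\mu_n([E-\eta,E+\eta])/(2\eta)\ge c$, with $c$ independent of $\eta$. So $g=G-\tilde f/2$ satisfies $|\operatorname{Im}g|\ge c/2$ and $g^2=-R(E)+O(\eta)$. Imaginary parts give $\operatorname{Re}g=O(\eta)$. Real parts then give $R(E)\ge c^2/8$. This proves the claims about $\hat\rho$.

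For a small fixed $\eta_1$ and $0<|\eta|\le\eta_1$, we may now define
$$m=\tilde f/2-i\operatorname{sgn}(\eta)\sqrt R,\qquad\text{so that}\qquad m(E\pm i0)=\tfrac12V_n'(E)\mp i\pi\hat\rho(E).$$
We have $\Psi=(G-m)(G+m-\tilde f)$. For $\eta>0$ the second factor has imaginary part at most $-c$. By (8) and conjugation, for $|\eta|\ge\eta_0$,
$$|G-m|\le\frac{C\ell}{n|\eta|}.\tag{9}$$
This extends to $0<|\eta|<\eta_0$, because $m$ is bounded and $|G'|\le C\ell/(n\eta^2)$ there by (a).

Apply $\bar\partial$ to the holomorphic function $\Psi=G^2-m^2-\tilde f(G-m)$. This gives $(2m-\tilde f)\bar\partial m=(m-G)\bar\partial\tilde f$. Since $|2m-\tilde f|\ge c$ and $\bar\partial\tilde f=\frac i2\eta f''(E)$,
$$|\bar\partial m|\le C\ell/n\qquad(\eta\ne0).\tag{10}$$

**Proof of (b).** By approximation, take $K=[a,b]$ where $a,b$ are not particles. Integrate around $K\times[-\eta_1,\eta_1]$. The residue theorem, Green's formula in each half of the rectangle, and (10) give
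$$\frac1{2\pi i}\oint(G-m)\,dz=\mu_n(K)-\int_K\hat\rho+O(\ell/n).$$
By (9), the part of the contour with $|\eta|\ge1/n$ contributes $O(\ell L/n)$. On the rest, $m$ contributes $O(1/n)$. For $G$, put $u_j=1/(n(a-\lambda_j))$ and use $|\arctan u-\frac u{1+u^2}|\le\frac{Cu^2}{1+u^2}$ to get
$$\Big|\int_{-1/n}^{1/n}G(a+i\eta)\,d\eta\Big|=\frac2n\Big|\sum_j\arctan u_j\Big|\le\frac Cn|G(a+i/n)|\le\frac{C\ell}n.$$
The same holds at $b$. Since $\ell L=o(L^2)$, (b) follows.

**Proof of (c).** Consider
$$\Xi(z)=m(z)-\frac1n\sum_{\lambda_j\notin(a,b)}\frac1{z-\lambda_j}-\int_a^b\frac{\hat\rho(y)\,dy}{z-y}=m-G+\int_{(a,b)}\frac{d\mu_n(y)-\hat\rho(y)dy}{z-y}.$$
By the Plemelj formula, $\Xi$ is continuous across $(a,b)$, and $n\Xi(x)$ is the quantity in (c). By (9), (b) and integration by parts, $|\Xi|\le CL^2/(n|\eta|)$.

Let $r=\frac12\min(x-a,b-x,\eta_1)$. Apply the Cauchy–Pompeiu formula to $\Xi(z)\big(1-(z-x)^2/r^2\big)$ on the disc $|z-x|\le r$. On the boundary circle the second factor has modulus $2|\eta|/r$. Together with (10), this gives $|\Xi(x)|\le CL^2/(nr)$. ∎

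On $\mathcal G$ we have $|\int_K(\hat\rho-\rho)|\le2n^{-\alpha}$ for all intervals $K\subset J$. Under (H2), $\mathcal G$ is nonempty for large $n$. So $\rho$ is a weak limit of uniformly Lipschitz functions, and is itself Lipschitz on $J$. In the application to $\mathrm{Sine}_\beta$ we will have $\rho=1$. In both cases, averaging over intervals of length $n^{-\alpha/2}$ gives
$$\sup_J|\hat\rho-\rho|\le Cn^{-\alpha/2}\quad\text{on }\mathcal G.\tag{11}$$
By (b), on $\mathcal G$ every particle-free subinterval of $J$ has length at most $CL^2/n$.

## 3. Comparison with a universal measure

Let $\Phi(t)=t-1-\log t$, which is convex and nonnegative. For $nL^{-4}\le M\le n$, let $\Pi_M$ be the probability measure with density proportional to $e^{-H}$ on the convex set $\mathcal R$, where
$$H(y)=\beta\sum_{i<l}\Phi\Big(\frac{y_l-y_i}{l-i}\Big),\qquad\mathcal R=\{0<y_1<\dots<y_M<M+1:\ |y_i-i|\le L^3\ \forall i\}.$$
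This measure does not depend on the potential.

A *block* is a string $x_i=\lambda_{j+i}$, $1\le i\le M$, with $M$ in the above range, whose neighbours $a=\lambda_j$ and $b=\lambda_{j+M+1}$ lie in $J$.

**Lemma 5.** *Fix $j$, $M$ and the particles outside the block. Suppose some position of the block gives a configuration in $\mathcal G$. Then there is a fixed function $\sigma=\rho+O(n^{-\alpha/2})$ on $[a,b]$ such that the variables $y_i=n\int_a^{x_i}\sigma$ satisfy $y\in\mathcal R$ on $\mathcal G$, and*
$$\mathbb P(y\in B\mid\text{exterior})\le e^{CL^8}\,\Pi_M(B)\qquad\text{for all Borel }B\subset\mathcal R.$$

*Proof.* **Choice of $\sigma$.** Take $\hat\rho$ from one configuration in $\mathcal G$ with the given exterior. By Proposition 4(b), $b-a\ge cL^{-4}$. Add a constant of size $O(L^2/(n(b-a)))$ to $\hat\rho$ to obtain $\sigma$ with $n\int_a^b\sigma=M+1$. Proposition 4(c) remains true on $(a,b)$ with $\sigma$ in place of $\hat\rho$.

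Now let $\hat\rho_1$ come from any configuration in $\mathcal G$ with the same exterior, and put $u(x)=n\int_a^x(\sigma-\hat\rho_1)$. Then $u(a)=0$ and $|u(b)|\le CL^2$. Integration by parts gives
$$\mathrm{p.v.}\!\int_a^b\frac{u'(y)\,dy}{x-y}=\frac{u(x)-u(a)}{x-a}+\frac{u(x)-u(b)}{b-x}+\mathrm{p.v.}\!\int_a^b\frac{u(x)-u(y)}{(x-y)^2}\,dy.$$
Subtracting the two instances of (c) shows that the left side is $O(L^2/\min(x-a,b-x))$. At an interior global maximum of $u$, all three terms on the right are nonnegative, so $u\le CL^2$. The same applies to $-u$. With (b), this gives $|y_i-i|\le CL^2$, so $y\in\mathcal R$.

**The quantiles are almost in equilibrium.** Define $\xi:[0,M+1]\to[a,b]$ by $n\int_a^{\xi(t)}\sigma=t$. Put $\xi_i=\xi(i)$ and $d_i=\min(i,M+1-i)$. We have
$$\xi'\asymp1/n,\qquad\xi'(t)/\xi'(t')=1+O(|t-t'|/n).\tag{12}$$
Let $\mathcal V(x)=\frac n2V_n(x)-\sum_{\lambda_k\notin(a,b)}\log|x-\lambda_k|$. We claim that
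$$e_i:=\sum_{l\ne i}\frac1{\xi_i-\xi_l}-\mathcal V'(\xi_i)=O(nL^2/d_i).\tag{13}$$
By (c), this holds with the sum replaced by $\mathrm{p.v.}\int_0^{M+1}dt/(\xi_i-\xi(t))$. By (12),
$$\frac1{\xi_i-\xi(t)}=\frac1{\xi'(i)(i-t)}+k_i(t),\qquad|k_i(t)|\le C,\quad|k_i'(t)|\le\frac C{|t-i|}.$$
The sum and the integral differ by $O(n/d_i)$ for the first term, and by $O(L)$ for the second. This proves (13).

**The density on $\mathcal R$.** For any $y\in\mathcal R$, the points $x_i=\xi(y_i)$ satisfy $|x_i-\xi_i|\le CL^3/n$. Expand each logarithm using $\log t=t-1-\Phi(t)$, and expand $V_n$ by Taylor's formula. The conditional log-density of $x$ becomes
$$\text{const}+\beta\sum_i(x_i-\xi_i)e_i-\beta\sum_{i<l}\Phi\Big(\frac{x_l-x_i}{\xi_l-\xi_i}\Big)-\mathcal B(y)+O(L^6),$$
where
$$\mathcal B(y)=\beta\sum_i\sum_{\lambda_k\notin(a,b)}\Phi\Big(\frac{x_i-\lambda_k}{\xi_i-\lambda_k}\Big)\ge0.$$
The linear term is $O(L^6)$ by (13). The log-Jacobian $\sum\log\xi'(y_i)$ is constant up to $O(L^3)$ by (12).

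Put $t_{il}=(y_l-y_i)/(l-i)$. By (12), $\frac{x_l-x_i}{\xi_l-\xi_i}=t_{il}(1+\epsilon_{il})$ with $\epsilon_{il}=O(L^3/n)$. Moreover,
$$\Phi(t(1+\epsilon))-\Phi(t)=(t-1)\epsilon+O(\epsilon^2),\qquad|t_{il}-1|\le\frac{2L^3}{l-i}.$$
These errors sum to $O(L^7)$. So on $\mathcal R$ the conditional density of $y$ is
$$Z^{-1}\exp\big(-H(y)-\mathcal B(y)+O(L^7)\big)\tag{14}$$
for some constant $Z$.

**The constant $Z$.** Let $y^0=(1,\dots,M)$ and $\mathcal R'=(1-\frac1n)\mathcal R+\frac1ny^0\subset\mathcal R$. Since $H$ is convex and $H\ge0=H(y^0)$,
$$\int_{\mathcal R'}e^{-H}\ge(1-\tfrac1n)^M\int_{\mathcal R}e^{-H}\ge c\int_{\mathcal R}e^{-H}.$$
On $\mathcal R'$, every argument $t$ of $\Phi$ in $\mathcal B$ is at least $c/n$, so $\Phi(t)\le CL(t-1)^2$. Proposition 4(a), with $\eta\asymp d_i/n$, then gives
$$\mathcal B\le CL^7\sum_i\sum_{\lambda_k\notin(a,b)}\frac1{n^2(\xi_i-\lambda_k)^2}\le CL^7\sum_i\frac{\ell+d_i}{d_i^2}\le CL^8\quad\text{on }\mathcal R'.$$
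The integral of (14) over $\mathcal R'$ is at most $1$. Hence $Z\ge e^{-CL^8}\int_{\mathcal R}e^{-H}$. Insert this into (14) and use $\mathcal B\ge0$. ∎

Write $g_i=n\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)$. Let $\operatorname{med}_M(s)$ be a median, under $\Pi_M$, of
$$\Lambda_s(y)=\sum_{i<M}(y_{i+1}-y_i-s)_+.$$

**Lemma 6.** *Let $s\ge1$. On $\mathcal G_0$, outside an event whose probability is negligible uniformly in $s$, every block satisfies*
$$\sum_{i=1}^{M-1}\big(g_{j+i}-s-\tfrac2L\big)_+-L^{20}\le\operatorname{med}_M(s)\le\sum_{i=1}^{M-1}\big(g_{j+i}-s+\tfrac2L\big)_++L^{20}.$$

*Proof.* Let $y,y'\in\mathcal R$ have consecutive differences $t_i,t_i'$. These are at most $3L^3$. We have
$$\Phi(t)+\Phi(t')-2\Phi\Big(\frac{t+t'}2\Big)=\log\frac{(t+t')^2}{4tt'}\ge\Big(\frac{t-t'}{t+t'}\Big)^2.$$
Also $\Lambda_{u+1/L}(y')-\Lambda_u(y)\le L\sum_i(t_i'-t_i)^2$ for every $u$. So if $\Lambda_{u+1/L}(y')-\Lambda_u(y)\ge L^{20}$, then
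$$H(y)+H(y')-2H\big(\tfrac{y+y'}2\big)\ge cL^{13}.$$
If this holds for all $y\in B$ and $y'\in B'$, the Prékopa–Leindler inequality gives $\Pi_M(B)\Pi_M(B')\le e^{-cL^{13}}$.

Take one of the two sets to be $\{\Lambda_s\le\operatorname{med}_M(s)\}$ or $\{\Lambda_s\ge\operatorname{med}_M(s)\}$. It follows that
$$\Lambda_{s+1/L}-L^{20}\le\operatorname{med}_M(s)\le\Lambda_{s-1/L}+L^{20}$$
outside a set of $\Pi_M$-measure $4e^{-cL^{13}}$. Lemma 5 transfers this to the block at the cost of a factor $e^{CL^8}$. On $\mathcal G$ we have $|y_{i+1}-y_i-g_{j+i}|\le CL^2n^{-\alpha/2}\le1/L$. A union bound over $j$ and $M$ completes the proof. ∎

## 4. A law of large numbers below the extreme size

Put
$$s_*=\frac1{2\pi}\Big(8\sqrt{L/\beta}+4-\frac8\beta\Big),\qquad\theta=\frac\pi2\sqrt{\beta L},\qquad h=L^{-1/4}.$$
A *level* is a sequence $s=s_*+O(h)$. Completing the square in (3) shows that, for every level,
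$$n\theta\,p(s)\sim C_\beta(\beta L)^{(1+\gamma_\beta)/2}e^{-\theta(s-s_*)}.\tag{15}$$
In particular, shifting a level by $O(1/L)$ changes $p$ by a factor $1+o(1)$.

Define
$$D(x)=2n\rho(x)\min_i|x-\lambda_i|,\qquad X(K,s)=n\mu\{x\in K:D(x)>s\}.$$
On $\mathcal G$, the density $\rho$ varies by $O(L^2/n)$ across each gap in $J$. Hence $D\le g_i+O(L^4/n)$ on the $i$-th gap, and for $s\ge0$,
$$X\big((\lambda_i,\lambda_{i+1}),s\big)=(g_i-s)_++O(L^4/n).\tag{16}$$
Summing over gaps, for every interval $K\subset J$,
$$X(K,s)=\sum_{i:\ \lambda_i,\lambda_{i+1}\in K}(g_i-s)_++O(L^4).\tag{17}$$

**Lemma 7.** *For every level $s$, and uniformly in $nL^{-4}\le M\le n$,*
$$\operatorname{med}_M(s)=(1+o(1))Mp(s)+O(L^{20}).$$

*Proof.* Condition $\mathcal X=\mathrm{Sine}_\beta$ on its points outside $[-4n,4n]$, and divide the inside points by $n$. By the DLR equations, they have a law of the form (1) on $[-4,4]$, with
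$$V_n(x)=-\frac2n\lim_{P\to\infty}\sum_{u\in\mathcal X,\ 4n<|u|\le P}\log|1-nx/u|.$$
Let $\Sigma_1=\lim_P\sum u^{-1}$ and $\Sigma_2=\sum u^{-2}$, summed over the same points. On $\mathcal U=(-3,3)$, the first three derivatives of $V_n$ are bounded by $C(|\Sigma_1|+n\Sigma_2)$.

Integration by parts, the variance bound and Minkowski's inequality show that $\Sigma_1$ and $n\Sigma_2-\frac12$ have second moments $O(L/n^2)$. So, with probability $1-O(L/n^2)$, (H1) holds with an absolute constant and there are at most $9n$ inside points. Chebyshev's inequality on a grid of $O(n^{1/10})$ points shows that (2) holds, with $\rho=1$ and $\alpha=\frac1{10}$, with probability $1-O(n^{-3/2})$.

Take $J=[-2,2]$, and apply Lemma 6 to the first $M$ particles to the right of $0$. Let $K^\pm=[0,M/n\pm2n^{-1/10}]$. By (2) and (17), with probability $1-O(n^{-3/2})$,
$$X(K^-,s+2/L)-2L^{20}\le\operatorname{med}_M(s)\le X(K^+,s-2/L)+2L^{20}.$$
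The median and both $X$'s lie in $[0,2n]$. By stationarity, $\mathbb EX(K^\pm,s')=n|K^\pm|p(s')$ for every level $s'$. Take expectations and use (15). ∎

From now on we work with (1) under (H1) and (H2). Choose finitely many intervals $J$ so that each component of $I$ lies in the interior of one of them. Let $\mathcal G$ be the intersection of their good events. Its complement has negligible probability.

**Proposition 8.** *Let $s\le s_*-h$ be a level. Let $K$ be an interval of length at least $L^{-3}$, contained in a fixed compact subset of the interior of some $J$. Except with negligible probability,*
$$X(K,s)=(1+o(1))\,n\mu(K)p(s).$$
*The $o(1)$ has a deterministic bound, uniform in $K$.*

*Proof.* On $\mathcal G$, the particles in $K$ form a block with $M\sim n\mu(K)$. Apply Lemma 6 at the levels $s\pm2/L$, then Lemma 7 and (17). This gives the claim up to an additive error $O(L^{20})$. That error is absorbed because $n\mu(K)p(s)\ge e^{cL^{1/4}}$ by (15). ∎

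## 5. Extrapolation to the extreme size

A *cell* is a sequence of intervals $K$ with $|K|\asymp L^{-2}$, at distance $o(1)$ from $I$. Write $K^+$ and $K^-$ for the cell enlarged or shrunk by $n^{-1/2}$ at each end. Cells and levels are arbitrary sequences, so the estimates below are uniform once the implied constants are fixed.

Fix $k$. Let $\mathcal A(\mathbf x,\mathbf s)$ be the event that $D(x_j)>s_j$ for all $j\le k$ and that any two of the $x_j$ are separated by a particle. Put
$$Y(\mathbf K,\mathbf s)=n^k\int_{K_1\times\dots\times K_k}\mathbb P(\mathcal A(\mathbf x,\mathbf s))\,\mu^{\otimes k}(d\mathbf x).$$

**Proposition 9.** *For all cells $K_j$, not necessarily distinct, and all levels $s_j$,*
$$Y(\mathbf K,\mathbf s)\sim\prod_{j=1}^kn\mu(K_j)p(s_j).\tag{18}$$

*Proof.* The right side is $e^{O(L^{1/4})}$, so negligible errors can be ignored.

**Step 1: all $s_j\le s_*-h$.** Let $Y^{\rm sep}$ be the part of the integral where the $x_j$ are pairwise at least $n^{-1/2}$ apart. On $\mathcal G$, such points are automatically separated by particles.

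Cut each cell into pieces of length between $L^{-3}$ and $2L^{-3}$, and apply Proposition 8 to every piece. Except with negligible probability, the set $\prod_j\{x\in K_j:D(x)>s_j\}$ has $(n\mu)^{\otimes k}$-measure asymptotic to the right side of (18). An interval of length $2n^{-1/2}$ meets at most two pieces of a cell, so tuples containing a close pair form a fraction $O(1/L)$ of this set. Hence (18) holds for both $Y$ and $Y^{\rm sep}$.

**Step 2: the upper bound.** We shrink the first hole by a map that expands everything else. Let $s_1'\le s_1$ be a level. Fix $x=x_1$, and put
$$d=\frac{s_1}{2n\rho(x)},\qquad d'=\frac{s_1'}{2n\rho(x)},\qquad t=d(d-d').$$
Let $\psi(y)=t\chi(y)/(x-y)$ for $|y-x|\ge d$, and extend $\psi$ linearly to $[x-d,x+d]$. Then $\|\psi'\|_\infty\le Ct/d^2=O(L^{-3/4})$ and $\|\psi\|_\infty\le1/n$.

The map $T=\mathrm{id}+\psi$ sends $[x-d,x+d]$ onto $[x-d',x+d']$. Outside $[x-d,x+d]$ we have $T'\ge1$, by the monotonicity of $\chi$.

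On $\mathcal A(\mathbf x,\mathbf s)$, the function $\psi$ agrees with $t\psi_x$ near every particle. If $\mathcal G$ also holds, Proposition 4(a) with $\eta=d$ gives
$$t\Big(n+\sum_i(x-\lambda_i)^{-2}\Big)\le\frac{Ct\ell}{d^2}=O(L^{-1/12}).$$
So by (5)–(7), $W_\psi=\frac\beta2n^2t\,\Psi(x)+o(1)$. Since $x$ is real, the square in (6) is nonnegative, and therefore $\Psi(x)\ge R(x)=\pi^2\hat\rho(x)^2$. With (11), this gives
$$W_\psi\ge\frac{\beta\pi^2}8s_1(s_1-s_1')-o(1)=\theta(s_1-s_1')-o(1).\tag{19}$$

On $\mathcal A(\mathbf x,\mathbf s)$ the other holes are disjoint from the first, so $T$ expands them. Also $\rho(Tx_j)=\rho(x_j)(1+O(1/n))$. Thus $T$ maps $\mathcal A(\mathbf x,\mathbf s)$ into $\mathcal A(\mathbf x',\mathbf s')$, where
$$\mathbf x'=(x,Tx_2,\dots,Tx_k),\qquad\mathbf s'=(s_1',s_2-1/L,\dots,s_k-1/L).$$
By (5) and (19),
$$\mathbb P(\mathcal A(\mathbf x,\mathbf s)\cap\mathcal G)\le(1+o(1))\,e^{-\theta(s_1-s_1')}\,\mathbb P(\mathcal A(\mathbf x',\mathbf s')).$$
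Integrate over $x_2,\dots,x_k\notin[x-d,x+d]$, using $T'\ge1$, and then over $x$. Up to a negligible error,
$$Y(\mathbf K,\mathbf s)\le(1+o(1))\,e^{-\theta(s_1-s_1')}\,Y(\mathbf K^+,\mathbf s').$$
By (15), $e^{-\theta(s_1-s_1')}\sim p(s_1)/p(s_1')$. Apply this to each coordinate in turn, lowering its level to at most $s_*-h$. Step 1 then gives the upper bound in (18).

**Step 3: the lower bound.** Choose $\delta=C''h>0$ so that $s_j-\delta\le s_*-h$ for all $j$. Let the $x_j$ be pairwise at least $n^{-1/2}$ apart, and put
$$d_j=\frac{s_j-\delta}{2n\rho(x_j)},\qquad\epsilon_j=\frac\delta{s_j-\delta}=O(L^{-3/4}).$$
Let $\psi^{(j)}$ be the continuous function, odd about $x_j$, that has slope $\epsilon_j$ for $|y-x_j|<d_j$, has slope $-\epsilon_j$ for $d_j<|y-x_j|<2d_j$, and vanishes elsewhere. These functions have disjoint supports. With $\psi=\sum_j\psi^{(j)}$, the maps $\mathrm{id}\pm\psi$ send $\mathcal A(\mathbf x,\mathbf s-\delta)$ onto $\mathcal A(\mathbf x,\mathbf s-\delta\pm\delta)$.

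We have
$$\psi^{(j)}[y,y']^2\le C\epsilon_j^2\,\frac{d_j^2}{(y-x_j)^2+d_j^2}\cdot\frac{d_j^2}{(y'-x_j)^2+d_j^2}.$$
So Proposition 4(a) gives $Q_\psi\le CL^{-3/2}\ell^2=o(1)$ on $\mathcal G$. As $S_\psi$ is linear in $\psi$, it follows that $W_\psi+W_{-\psi}=o(1)$ on $\mathcal G$. By Cauchy–Schwarz and (5),
$$\mathbb P(\mathcal A(\mathbf x,\mathbf s-\delta)\cap\mathcal G)\le(1+o(1))\sqrt{\mathbb P(\mathcal A(\mathbf x,\mathbf s))\,\mathbb P(\mathcal A(\mathbf x,\mathbf s-2\delta))}.$$
Integrating and using Cauchy–Schwarz again,
$$Y(\mathbf K,\mathbf s)\ge(1-o(1))\frac{Y^{\rm sep}(\mathbf K,\mathbf s-\delta)^2}{Y(\mathbf K,\mathbf s-2\delta)}.$$
Step 1 evaluates the right side, and $p(s-\delta)^2/p(s-2\delta)\sim p(s)$ by (15). ∎

## 6. Proof of Theorem 1

**From holes to gaps.** Let $\mathsf N(\mathbf K,\mathbf s)$ be the expected number of $k$-tuples of distinct indices with $\lambda_{i_j}\in K_j$ and $g_{i_j}>s_j$ for all $j$. We claim that, for all cells and levels,
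$$\mathsf N(\mathbf K,\mathbf s)\sim\prod_{j=1}^kn\theta\,\mu(K_j)p(s_j).\tag{20}$$

Fix $\epsilon>0$ and let $\delta=\epsilon/\theta$. Define $Y^\delta$ like $Y$, but with the conditions $s_j<D(x_j)\le s_j+\delta$. Inclusion–exclusion, (18) and (15) give
$$Y^\delta(\mathbf K,\mathbf s)\sim(1-e^{-\epsilon})^k\prod_jn\mu(K_j)p(s_j).$$

On $\mathcal G$, consider the $n\mu$-measure of $\{s<D\le s+\delta\}$ inside the $i$-th gap. By (16) it is at most $(1+o(1))\delta$, and it equals $(1+o(1))\delta$ if $g_i\ge s+\delta$. It vanishes if $g_i\le s-\delta$. Therefore
$$(1-o(1))\,Y^\delta(\mathbf K^-,\mathbf s+\delta)\le\delta^k\,\mathsf N(\mathbf K,\mathbf s)\le(1+o(1))\,Y^\delta(\mathbf K^+,\mathbf s-\delta).$$
Letting $n\to\infty$ and then $\epsilon\to0$ proves (20).

**Summing over cells.** The function $v\ge0$ is Lipschitz and vanishes somewhere on $I$, so $c/L\le A_n\le C$. Partition $I$ into cells of length between $L^{-2}$ and $2L^{-2}$. Each cell has $\nu_n$-mass $O(1/L)$.

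For fixed $t$, the condition $\tau_i>t$ reads $g_i>s(\lambda_i)$, where
$$s(x)=(1+v(x))\,r_n(t+\log A_n)/(2\pi).$$
On a cell, $s(x)$ oscillates by $O(L^{-3/2})=o(1/\theta)$. We may therefore bound it above and below by constant thresholds.

Suppose first that $v\le L^{-3/4}$ somewhere on the cell $K$. Then $s(x)$ is a level for $x\in K$, and
$$\theta(s(x)-s_*)=t+\log\big(C_\beta(\beta L)^{(1+\gamma_\beta)/2}A_n\big)+2Lv(x)+o(1).$$
By (15), the factor belonging to $K$ in (20) is $(1+o(1))e^{-t}\nu_n(K)$.

On each remaining cell, lower the threshold by replacing $v$ with $L^{-3/4}$. The resulting factors sum to $O(Le^{-2L^{1/4}})=o(1)$. The total $\nu_n$-mass of these cells is also $o(1)$.

For an interval $B\subset[0,1]$, the set $I\cap F_n^{-1}(B)$ has $\nu_n$-mass $|B|$. It is a union of cells, up to parts of at most two cells. Summing (20) therefore gives, for all intervals $B_j$ and all $t_j\in\mathbb R$,
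$$\mathbb E\,\#\{(i_1,\dots,i_k)\text{ distinct}:F_n(\lambda_{i_j})\in B_j,\ \tau_{i_j}>t_j\ \forall j\}\longrightarrow\prod_{j=1}^k|B_j|e^{-t_j}.$$

Taking differences, the joint factorial moments of the counts in disjoint rectangles $B\times(t,t']$, with $t'\le\infty$, converge to those of independent Poisson variables. This proves the convergence of the point process, and (4) follows.

On $\mathcal G$, the extra condition $\lambda_{i+1}\in I$ affects only $O(1)$ cells. Their total contribution is $o(1)$. ∎

## 7. Proofs of Proposition 2 and Corollary 3

*Proof of Proposition 2.* (H1) is clear on a small bounded neighbourhood $\mathcal U$ of $I$. For (H2) we use the standard energy argument; compare [CHM].

Let $\mu$ be the equilibrium measure, which has compact support, and let $U(z)=-\int\log|z-y|\,d\mu(y)$. By the Euler–Lagrange conditions [ST], there is a constant $c_V$ such that $V_{\rm eff}=V+2U-c_V$ is nonnegative Lebesgue-a.e. and vanishes $\mu$-a.e. Since $\int\rho^{1+\epsilon}<\infty$, the function $U$ is Hölder continuous on $\mathbb C$, and $\log(w/\rho)$ is $\mu$-integrable.

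The symmetrised density is $Z^{-1}e^{-\beta n^2\mathcal F/2}\prod_iw(\lambda_i)e^{-\beta nV_{\rm eff}(\lambda_i)/2}$, where
$$\mathcal F=-\frac1{n^2}\sum_{i\ne j}\log|\lambda_i-\lambda_j|-2\int U\,d\mu_n+\int U\,d\mu.$$
Jensen's inequality with respect to $\mu^{\otimes n}$ gives $Z\ge e^{-Cn}$. Also $\int we^{-\beta nV_{\rm eff}/2}\le C$. So $\mathbb P(\mathcal F>n^{-1/2})$ is negligible.

Let $\tilde\mu_n$ be obtained by spreading each atom of $\mu_n$ uniformly over a circle of radius $n^{-C'}$, with $C'$ large. Superharmonicity of $-\log|\cdot|$ and Hölder continuity of $U$ bound the logarithmic energy of $\tilde\mu_n-\mu$ by $\mathcal F+CL/n$. Hence, on $\{\mathcal F\le n^{-1/2}\}$, every compactly supported Lipschitz function $g$ on $\mathbb C$ satisfies
$$\Big|\int g\,d(\tilde\mu_n-\mu)\Big|\le Cn^{-1/4}\Big(\int_{\mathbb C}|\nabla g|^2\Big)^{1/2}.$$
Approximate $\mathbf 1_K$ on $\mathbb R$ from above and below by such functions, with Lipschitz constant $O(n^{1/6})$ and support within $n^{-1/6}$ of $K$. This gives $|\mu_n(K)-\mu(K)|\le Cn^{-1/6}$ for all intervals $K\subset\mathcal U$. So (H2) holds with $\alpha=1/7$. ∎

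*Proof of Corollary 3.* **(a)** Take $\omega\equiv\rho_I$. Laplace's method gives $A_n\sim A(2L)^{-1/q}$.

**(b)** For the GOE, apply (a) with $\beta=1$, $V=x^2/2$, $\gamma_1=-\frac18$ and $q=1$.

For Wigner matrices we use [LLM, Corollary 2.6]. It states that, for smooth $S$, the expectations of $S(n\Delta_{(k)}/\sqrt L)$ for a real generalised Wigner matrix and for the GOE differ by at most $Cn^{-c}\|S\|_{C^d}$, for some fixed $d$. A fixed smooth, compactly supported function of $\tau$ corresponds to $\|S\|_{C^d}=O(L^d)$. So the limit law is the same as for the GOE.

**(c)** The substitution $\lambda=\tan(\phi/2)$ turns the circular ensemble into (1), with
$$V_n(\lambda)=\Big(1+\frac{2-\beta}{\beta n}\Big)\log(1+\lambda^2),\qquad\rho(\lambda)=\frac1{\pi(1+\lambda^2)}.$$
(H1) is clear. (H2) follows from the energy argument above, run on the unit circle with $\mu$ uniform and $V_{\rm eff}=0$.

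Take $\omega=\rho$, so that $A_n=\mu(I)$ and $2\pi\rho\,d\lambda=d\phi$. On $\mathcal G$ we have $2\pi g_i=n(\phi_{i+1}-\phi_i)+O(L^4/n)$. Theorem 1 and rotation invariance therefore give the claim on every proper closed arc.

In particular, an arc of length $\epsilon$ contains a point with $\tau_i>t$ with limiting probability at most $\epsilon e^{-t}$. Apply the claim to the complementary arc and let $\epsilon\to0$. ∎
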